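\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\sdp}{\operatorname{sdp}}
\newcommand{\obj}{\operatorname{obj}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\sect}[1]{\bigskip\noindent{\large\bf #1}\par\nopagebreak\smallskip\noindent}
\newcommand{\stmt}[1]{\par\smallskip{\bf #1}\ }
\newcommand{\done}{\hfill$\Box$\par\smallskip}

\begin{document}

\begin{center}
{\Large\bf Random Instances Are Hard for Every Semidefinite\\[0.2cm]
Relaxation, with Application to $k$-SAT and Cliques}\\[0.5cm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{quotation}
\noindent{\small{\bf Abstract.} This paper proves average-case lower bounds on the size of arbitrary semidefinite relaxations. We first show that, after a little noise, every function with positive semidefinite values on a product space is extremely close to a low-degree function with positive semidefinite values. It follows that a second moment calculation for forced satisfiable instances, truncated to low degree, gives a size lower bound. For random 3-SAT at any constant density, certifying that no assignment satisfies a $1-\varepsilon$ fraction of the clauses requires size $2^{\Omega(n/\ln^2 n)}$. We obtain bounds of the same kind for random $k$-SAT at higher densities and for Model RD of Xu and Li. For $G(n,1/2)$, certifying that the clique number is below $n^{1/2-\varepsilon}$ requires size $n^{\Omega(\ln n)}$, which is optimal. As a consequence, the known lower bound for approximating Max 3-SAT beyond $7/8$ rises from quasi-polynomial to $2^{\Omega(n/\ln^2 n)}$.}
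\end{quotation}

\sect{1. Introduction}
Well above its satisfiability threshold, a random constraint satisfaction problem (CSP) has no assignment that comes close to satisfying it. This follows from a short counting argument, yet it seems very hard to certify for a given instance. The same is true of the absence of large cliques in a random graph. Much of the evidence consists of lower bounds for particular proof systems. Chv\'atal and Szemer\'edi [8] treated resolution on random $k$-SAT, and Xu and Li [27] treated tree-like resolution on CSPs with growing domains. Recent work reaches systems with modular counting [9, 21], and there are bounds for cliques in regular resolution and in Sherali--Adams with bounded coefficients [2, 10]. For the sum-of-squares hierarchy of semidefinite programs, nearly tight degree bounds are known both for random CSPs [14, 18, 24] and for cliques [3].

A bound for one hierarchy leaves open the possibility that another semidefinite program of the same size does much better. The study of all relaxations of a given size began with Yannakakis [28]. For linear programs there are exponential bounds for exact problems [12] and weakly exponential bounds for approximating CSPs [7, 17]. Brown-Cohen and Raghavendra [6] extended the latter to the refutation of random CSPs. For semidefinite programs, the strongest results known to us on these problems are those of Lee, Raghavendra and Steurer [19]. They proved a bound of $2^{\Omega(n^{2/13})}$ for the correlation polytope and a bound of $n^{\Omega(\ln n/\ln\ln n)}$ for approximating Max 3-SAT beyond $7/8$. Their hard instances involve only a small subset of the variables, so their theorems do not cover random instances. This leaves the following question: {\em can some small semidefinite relaxation refute random 3-SAT, or certify that a random graph has no large clique?}

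We show that the answer is no. Our starting point is an idea of Xu and Li [27]. They compared random instances with {\it forced satisfiable} instances, which are generated around a hidden assignment. They argued that forcing has almost no effect when $\E[N^2]/\E^2[N]$ tends to 1, where $N$ is the number of solutions. (The comparison was later developed as quiet planting; see [1].) Above the threshold this ratio is huge. Its low-degree part, however, still tends to 1, because small sub-problems are sparse. The truncated ratio is the squared norm of the low-degree likelihood ratio of [15, 16], which is widely used to predict hardness. We prove that it gives an unconditional lower bound against every semidefinite relaxation. In outline, small certificates for random instances can be turned into low-degree certificates. These remain nearly valid on forced satisfiable instances, where the certified statement is false.

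In this paper, we first prove the approximation theorem that produces low-degree certificates (Theorem 1) and derive a general inequality from it (Theorem 3). We then apply the method to random $k$-SAT, Model RD and cliques (Theorems 4, 5 and 6). Making a factorization low-degree, and lowering the degree further by a random restriction, are ideas from [19]. Averaging certificates over resampled instances appears in [16], where it leads to spectral algorithms. What is new here is a decomposition that keeps the certificate positive semidefinite at every point, with a nearly exponentially small error.

\sect{2. Random Models and Semidefinite Relaxations}
A maximization problem has a finite set $X$ of assignments, a finite set $\Omega$ of instances, and a value $\val_b(x)$ for $b\in\Omega$ and $x\in X$. For a CSP, the value is the fraction of constraints satisfied. In both CSP models below there are $n$ variables and $m$ constraints. The {\it scopes} of the constraints are independent uniform $k$-tuples of distinct variables, with $k$ fixed. ``Almost surely'' means with probability $1-o(1)$ as $n\to\infty$.

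\stmt{Random $k$-SAT:} The domain size is $d=2$ and $m=\Delta n$. Each scope is made into a clause by choosing independent uniform signs.

\stmt{Model RD} ([27]; see also [26]){\bf:} The domain size is $d=n^\alpha$ and $m=\rho n\ln n$. In each constraint, each of the $d^k$ tuples is forbidden independently with probability $p$. Here $\alpha,\rho>0$ and $0<p<1$ are constants. The instance is almost surely unsatisfiable if $\rho>-\alpha/\ln(1-p)$.

\stmt{Clique:} The instance is $G\sim G(n,1/2)$, and an assignment is a set $S$ of vertices. Following [4], we put $\val_G(S)=|S|-\beta\,\bar e_G(S)$, where $\bar e_G(S)$ counts the non-edges inside $S$. We allow any penalty $1\le\beta\le n$. The maximum value is the clique number.

\smallskip
We write psd for positive semidefinite, $\langle A,B\rangle$ for the trace inner product, and $|A|$ for the Frobenius norm of a matrix.

\stmt{Definition 1} A {\it semidefinite relaxation of size $r$} consists of real psd $r\times r$ matrices $B_x$ for $x\in X$, an affine space $\mathcal A$ of symmetric matrices containing them, and, for each instance $b$, an affine function $\obj_b$ with $\obj_b(B_x)=\val_b(x)$ for all $x$. Its value is
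\[
\sdp(b)=\sup\{\obj_b(Y):Y\in\mathcal A,\ Y\succeq0\}.
\]

This is the model of [19]. The instance enters only through the objective, and the relaxation need not be efficiently constructible. The model includes linear programs, and it includes degree-$2q$ sum-of-squares over the Boolean cube with $r\le(n+1)^q$. For CSPs we allow more: the relaxation may be chosen after the scopes are revealed.

The next two lemmas are standard; see [12, 13] for the first and [5] for the second. We include proofs of the forms we need.

\stmt{Lemma 1} Take a relaxation and nonnegative functions $g_1,\dots,g_q$ on $X$. Let $B'_x=B_x\oplus\operatorname{diag}(1,g_1(x),\dots,g_q(x))$. Let $v(b)$ be the supremum of $\obj_b$, applied to the first block, over the psd matrices in the affine hull of the $B'_x$. Then $v(b)\le\sdp(b)$. Moreover, for every real $\theta\ge v(b)$ there is a psd matrix $A$ with $\theta-\val_b(x)=\langle A,B'_x\rangle$ for all $x$.

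{\bf Proof:} The first block of a feasible matrix is feasible for the original relaxation, so $v(b)\le\sdp(b)$. Restrict all matrices to the range of $\sum_xB'_x$. The average of the $B'_x$ is then strictly feasible, so strong duality gives $A$ for $\theta=v(b)$. For larger $\theta$, use the diagonal entry that is constantly 1.\done

\stmt{Lemma 2} Let $A_b$ and $B_x$ be psd $r\times r$ matrices, with some $B_x\ne0$. Without changing any $\langle A_b,B_x\rangle$ or increasing $r$, we may assume that the identity $\Id$ is a convex combination of the $B_x$, that $\Tr B_x\le r$, and that $\Tr A_b\le\max_x\langle A_b,B_x\rangle$.

{\bf Proof:} Restrict to the range of $\sum_xB_x$, and let $C$ maximize the determinant on the convex hull of the $B_x$. Replace $B_x$ by $C^{-1/2}B_xC^{-1/2}$ and $A_b$ by $C^{1/2}A_bC^{1/2}$. The derivative of $\det((1-s)\Id+sB_x)$ at $s=0$ is $\Tr B_x-\Tr\Id$, and it cannot be positive. Finally, $\Tr A_b=\langle A_b,\Id\rangle$ is an average of the numbers $\langle A_b,B_x\rangle$.\done

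\sect{3. Positive Low-Degree Approximation}
Let $\Omega=\Omega_1\times\dots\times\Omega_m$ be a finite set with a product probability measure $\mu$ of full support. For $S\subseteq[m]$, let $\E_S$ average over the coordinates in $S$. Every function has an orthogonal decomposition $F=\sum_{I\subseteq[m]}F_I$, where $F_I$ depends only on the coordinates in $I$ and $\E_{\{i\}}F_I=0$ for $i\in I$ [20]. The {\it degree} of $F$ is the largest $|I|$ with $F_I\neq0$. The degree of a product is at most the sum of the degrees. For complex $z$ and real $t\ge0$, put
\[
T_zF=\sum_Iz^{|I|}F_I,\qquad P_t=T_{e^{-t}}.
\]
Thus $P_t$ averages over resampling each coordinate independently with probability $1-e^{-t}$.

For a function whose values are complex matrices, possibly rectangular, put $\|F\|_s=(\E\Tr(FF^*)^{s/2})^{1/s}$. Let $\|F\|_\infty$ be the largest operator norm of a value. Note that $\|FF^*\|_4=\|F\|_8^2$. For $0\le z\le1$, the operator $T_z$ is an average of operators $\E_S$. Hence it contracts all these norms and preserves psd functions. This section proves the following result.

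\stmt{Theorem 1} For every $0<t\le1$ there are constants $c_t>0$ and $D_t$, depending only on $t$, with the following property. Let $A$ be a function from $\Omega$ to the real psd $r\times r$ matrices, and let $D\ge D_t$. Then there is a function $Q$ from $\Omega$ to the real psd matrices, of degree at most $D$, such that
\[
\|Q-P_tA\|_4\le\exp(-c_tD/\ln^2D)\,\|A\|_4 .
\]

The plan is to write $A=UU^*$ and apply the noise gradually. Components of $U$ that meet the resampled coordinates in different sets no longer interact. We can therefore split off the components that meet them too often, and both parts stay psd. The part that is kept is nearly a low-degree square. The part that is split off is smaller than $A$, so we take its square root and repeat. The tests are arranged so that a part split off late, when much of the noise has been spent, is very small.

We use Stein's interpolation theorem [25], in its version for noncommutative $L_p$ spaces (see [22]).

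\stmt{Theorem 2} (Stein) Let $\mathcal L_\zeta$ be linear maps from $r\times r$ matrix functions on $\Omega$ to $r\times r'$ matrix functions on $\Omega$, analytic and bounded in $\zeta$ on the strip $0\le\Imag\zeta\le h$. Suppose that for all $U$ we have $\|\mathcal L_\zeta U\|_\infty\le\|U\|_\infty$ when $\Imag\zeta=0$, and $\|\mathcal L_\zeta U\|_2\le M\|U\|_2$ when $\Imag\zeta=h$. Then $\|\mathcal L_\zeta U\|_8\le M^{1/4}\|U\|_8$ when $\Imag\zeta=h/4$.

\smallskip
Fix $0<t\le1$ and an integer $J\ge1$. Put $R=2^J$ and $\delta=t/(2R)$.

\stmt{Definition 2} Let $\tau_1,\dots,\tau_m\in\{1,\dots,2R,\infty\}$ be independent, with $\Pr(\tau_i>a)=e^{-a\delta}$ for $0\le a\le2R$. Put $S(a)=\{i:\tau_i\le a\}$, $C_0=S(1)$, and $C_j=S(2^j)\setminus S(2^{j-1})$ for $1\le j\le J$. A set $I$ {\it passes test $j$} if
\[
|I\cap C_j|\le\theta_j,\qquad\text{where }\theta_j=24j^22^j.
\]
For a matrix function $U$, let $U^{[j]}$ be the sum of the $U_I$ over the sets that pass tests $0,\dots,j$. Put $U^{[-1]}=U$ and $U^{(j)}=U^{[j-1]}-U^{[j]}$. These functions depend on $\tau$.

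\stmt{Definition 3} Let $Y=Y^\tau$ be a matrix function depending on $\tau$, and let $0\le a\le 2R$. Define $\mathcal W_a(Y)(b)$ as a row of blocks indexed by the pairs $(\tau,b')$ with $b'\in\Omega$. The block is $\sqrt{\Pr(\tau)\mu(b')}$ times the value of $Y^\tau$ at the point that agrees with $b'$ on $S(a)$ and with $b$ elsewhere. Put
\[
\Phi_a(Y)=\mathcal W_a(Y)\mathcal W_a(Y)^*=\E_\tau\E_{S(a)}[YY^*],
\qquad G_j=\Phi_{2^j}(U^{(j)}).
\]

If $Y^\tau$ is the sum of the $U_I$ over a family $\mathcal F(\tau)$, then orthogonality gives
\begin{equation}
\|T_z\mathcal W_a(Y)\|_2^2=\sum_I\|U_I\|_2^2\ \E_\tau\!\left[\mathbf 1_{I\in\mathcal F(\tau)}\,|z|^{2|I\setminus S(a)|}\right].
\end{equation}

\stmt{Lemma 3} For every $U$ and $0\le j\le J$ we have $0\preceq G_j\preceq P_{2^j\delta}(UU^*)$. For $R\le a\le2R$,
\begin{equation}
P_{a\delta}(UU^*)=\Phi_a(U^{[J]})+\sum_{j=0}^JP_{(a-2^j)\delta}G_j .
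\end{equation}

{\bf Proof:} Let $a\ge2^j$. If $I$ passes test $j$ and $I'$ fails it, then some $i\in C_j\subseteq S(a)$ lies in $I'$ but not in $I$. Averaging over coordinate $i$ shows that $\E_{S(a)}[U_IU_{I'}^*]=0$. Hence
\[
\Phi_a(U^{[j-1]})=\Phi_a(U^{[j]})+\Phi_a(U^{(j)}).
\]
Also $\Phi_a(U)=P_{a\delta}(UU^*)$. Summing over tests $0,\dots,j$ with $a=2^j$ proves the first claim.

The function $U^{(j)}$ is determined by $C_0,\dots,C_j$. Given these sets, $S(a)$ is distributed as the union of $S(2^j)$ and an independent copy of $S(a-2^j)$. So $\Phi_a(U^{(j)})=P_{(a-2^j)\delta}G_j$, and summing over all tests gives (2).\done

\stmt{Lemma 4} Let $A$ be a psd function and let $U=A^{1/2}$ be its psd square root. Then $\|G_0\|_4\le\frac35\|A\|_4$, and $\|G_j\|_4\le4^{-2^j}\|A\|_4$ for $1\le j\le J$.

{\bf Proof:} Since $\theta_0=0$, we have $U^{(0)}=U-\E_{S(1)}U$. Therefore
\[
G_0(b)=\tfrac12\E\left[(U(b')-U(b''))^2\right],
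\]
where $b'$ and $b''$ come from $b$ by two independent resamplings of the same random set $S(1)$. For psd matrices $U',U''$ we have $-U''\preceq U'-U''\preceq U'$. By monotonicity of eigenvalues, applied to the positive and negative ones separately,
\[
\Tr(U'-U'')^8\le\Tr(U')^8+\Tr(U'')^8.
\]
When $b\sim\mu$, both $b'$ and $b''$ have law $\mu$. Jensen's inequality now gives $\|G_0\|_4^4\le\frac2{16}\|A\|_4^4$, and $8^{-1/4}<\frac35$.

Let $j\ge1$ and $\pi_j=\Pr(i\in C_j)$. The time interval of $C_j$ follows that of $C_{j-1}$ and is at most twice as long, so $\pi_j\le2\pi_{j-1}$. For every $I$, with $0^0=1$,
\[
\E_\tau\left[\Big(1-\frac1j\Big)^{|I\cap C_{j-1}|}\Big(1+\frac1{2j}\Big)^{|I\cap C_j|}\right]
=\Big(1-\frac{\pi_{j-1}}j+\frac{\pi_j}{2j}\Big)^{|I|}\le1.
\]
Let $q_j$ be the maximum over $I$ of the probability that $I$ passes test $j-1$ and fails test $j$. Markov's inequality gives $q_1\le(3/2)^{-48}\le e^{-12}$. For $j\ge2$ it gives
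\[
\ln q_j\le\frac{\theta_{j-1}}{j-1}-\frac{\theta_j}{2j+1}
=-12\cdot2^j\,\frac{j+1}{2j+1}\le-6\cdot2^j.
\]

Consider the linear map $U\mapsto\mathcal W_{2^j}(U^{(j)})$ on all complex matrix functions. By Lemma 3 it contracts $\|\cdot\|_\infty$. By (1) its norm for $\|\cdot\|_2$ is at most $q_j^{1/2}$. Theorem 2, applied to a constant family, bounds its norm for $\|\cdot\|_8$ by $q_j^{1/8}$. Thus $\|G_j\|_4\le q_j^{1/4}\|A\|_4$, and $e^{-3/2}<\frac14$.\done

Let $\mathcal E_t=\{\cos^2\zeta:|\Imag\zeta|\le\sqrt t/24\}$. This is a filled ellipse with foci 0 and 1, and it contains the point $1+t/576$.

\stmt{Lemma 5} For every $U$, every $R\le a\le2R$ and every $z\in\mathcal E_t$,
\[
\|T_z\mathcal W_a(U^{[J]})\|_8\le2^{3J^2R}\|U\|_8 .
\]

{\bf Proof:} Put $\mathcal L_\zeta U=T_{\cos^2\zeta}\mathcal W_a(U^{[J]})$ and $h=\sqrt t/6$. For real $\zeta$ we have $\cos^2\zeta\in[0,1]$. By (2), $\Phi_a(U^{[J]})\preceq P_{a\delta}(UU^*)$, so $\mathcal L_\zeta$ contracts $\|\cdot\|_\infty$.

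For $\Imag\zeta=h$, the number $z=\cos^2\zeta$ satisfies $|z|^2\le\cosh^4h\le e^{2h^2}\le e^{t/16}$. Also $\pi_J=e^{-t/4}-e^{-t/2}\ge t/8$. The indicator of passing test $J$ is at most $2^{\theta_J-|I\cap C_J|}$. So the expectation in (1) is at most
\[
2^{\theta_J}\left(e^{t/16}(1-\pi_J/2)\right)^{|I|}\le2^{\theta_J}.
\]
Theorem 2 gives the bound $2^{\theta_J/8}=2^{3J^2R}$ on the line $\Imag\zeta=h/4$. This line is mapped onto the boundary of $\mathcal E_t$, and the maximum principle extends the bound to the interior.\done

\stmt{Lemma 6} For every psd function $A$ there are a matrix function $W$ with $r$ rows and a psd function $E$ such that $P_tA=WW^*+E$,
\[
\|E\|_4\le4(3/4)^R\|A\|_4,\qquad\text{and}\qquad
\|T_zW\|_8\le2^{3J^2R+1}\|A\|_4^{1/2}\quad(z\in\mathcal E_t).
\]

{\bf Proof:} Write $G_j(A')$ for the function $G_j$ obtained from $U=(A')^{1/2}$. Put $A_0=A$, and for $1\le i<2R$ define
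\[
A_i=\sum_{\substack{0\le l<R,\ 0\le j\le J\\ l+2^j=i}}G_j(A_l).
\]
These functions are psd. Since $\frac35\cdot\frac43+\sum_{j\ge1}3^{-2^j}<1$, Lemma 4 and induction give $\|A_i\|_4\le(3/4)^i\|A\|_4$.

For $0\le l<R$, apply (2) with $U=A_l^{1/2}$ and $a=2R-l$, and put $W_l=\mathcal W_a(U^{[J]})$. Adding these $R$ identities gives
\[
\sum_{l=0}^{R-1}P_{(2R-l)\delta}A_l=\sum_{l=0}^{R-1}W_lW_l^*+\sum_{i=1}^{2R-1}P_{(2R-i)\delta}A_i .
\]
The terms with $A_1,\dots,A_{R-1}$ cancel. So we can take $W=(W_0,\dots,W_{R-1})$ and $E=\sum_{i=R}^{2R-1}P_{(2R-i)\delta}A_i$. The bound on $E$ is a geometric sum. Finally, by Lemma 5,
\[
\|T_zW\|_8^2\le\sum_l\|T_zW_l\|_8^2\le2^{6J^2R}\sum_l\|A_l\|_4\le2^{6J^2R+2}\|A\|_4 .
\]
\done

We now complete the proof of Theorem 1. The use of a conformal map for low-degree approximation follows Eskenazis and Ivanisvili [11]. Assume $\|A\|_4=1$ and put $D'=\lfloor D/2\rfloor$. Let $\varphi$ map the interior of $\mathcal E_t$ conformally onto the unit disk, with $\varphi(0)=0$. Then $\kappa=|\varphi(1)|<1$ depends only on $t$. Take the largest $J$ with $2^{3J^2R+1}\le\kappa^{-D'/2}$. For large $D$ it exists, and $R=\Omega_t(D/\ln^2D)$. Let $W$ and $E$ be given by Lemma 6.

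Let $V$ be a function of degree at most $D'$ that is nearest to $W$ in $\|\cdot\|_8$. By the Hahn--Banach theorem, $\|W-V\|_8=\psi(W)$ for a linear functional $\psi$ of norm at most 1 that vanishes on all functions of degree at most $D'$. The polynomial $f(z)=\psi(T_zW)$ is divisible by $z^{D'+1}$ and is bounded by $\kappa^{-D'/2}$ on $\mathcal E_t$. The Schwarz lemma, applied to $f\circ\varphi^{-1}$, gives
\[
\|W-V\|_8=f(1)\le\kappa^{D'/2}.
\]
Since $WW^*\preceq P_tA$, we have $\|W\|_8\le1$ and $\|V\|_8\le2$. By H\"older's inequality,
\[
\|VV^*-P_tA\|_4\le3\kappa^{D'/2}+4(3/4)^R .
\]
Let $Q$ be the entrywise real part of $VV^*$. It is psd, has degree at most $D$, and is no farther from the real function $P_tA$. This proves Theorem 1.

\sect{4. Forced Satisfiable Instances and the Truncated Second Moment}
Let $\PP$ be any distribution on pairs $(b,x)\in\Omega\times X$. We think of $b$ as an instance generated around the hidden assignment $x$. Let $L$ be the density of its $b$-marginal with respect to $\mu$. Expectations without a subscript refer to $\mu$.

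\stmt{Definition 4} Put $L^{\le D}=\sum_{|I|\le D}L_I$ and $\Lambda_D=\|L^{\le D}\|_2$. We call $\Lambda_D^2$ the {\it truncated second moment}. It is at least 1.

\smallskip
For the forced satisfiable instances of [27] we have $L=N/\E[N]$, so $\Lambda_m^2$ is exactly $\E[N^2]/\E^2[N]$. The next theorem says that if the truncated moment is small, then a small relaxation gives random instances nearly the value that the hidden assignment has after noise.

\stmt{Theorem 3} Let $0<t\le1$ and $D\ge D_t$. Suppose that each function $f_x(b)=\val_b(x)$ has degree at most $D$. Suppose that $v:\Omega\to\mathbb R$ satisfies
\[
v(b)-\val_b(x)=\langle A_b,B_x\rangle\le1\qquad\text{for all }b,x,
\]
with real psd $r\times r$ matrices $A_b,B_x$. Then for every $\PP$, with $\Lambda=\Lambda_{2D}$,
\[
\E v\ \ge\ \E_\PP\big[(P_tf_x)(b)\big]-\sqrt{(\Lambda^2-1)\Var v}-3\Lambda r^2\exp(-c_tD/\ln^2D).
\]

{\bf Proof:} If all $B_x$ vanish, take $A_b=0$ and $B_x=\Id$ instead. Normalize as in Lemma 2, and view $A$ as a function of $b$. Then $\|A\|_4\le1$. Take $Q$ from Theorem 1, and put $F=Q-P_tA$ and $\eta=\exp(-c_tD/\ln^2D)$, so that $\|F\|_4\le\eta$. Let $\Pi$ be the orthogonal projection onto the span of the matrices $B_x-\Id$, and define
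\[
u=P_tv+\Tr F,\qquad H=\Pi F .
\]

We claim that $u$ and $H$ have degree at most $D$. Since $\Id$ is a convex combination of the $B_x$, the function $\bar f=v-\Tr A$ is a convex combination of the $f_x$. So $u=P_t\bar f+\Tr Q$ has degree at most $D$. Next, $\Pi A$ is a fixed linear function of the quantities $\langle A,B_x-\Id\rangle=\bar f-f_x$. So $\Pi A$ has degree at most $D$, and hence so does $H=\Pi Q-P_t\Pi A$.

Because $Q$ is psd at every point, we have for all $b$ and $x$
\begin{equation}
0\le\langle Q,B_x\rangle=u-P_tf_x+\langle H,B_x-\Id\rangle\le u-P_tf_x+2r|H|.
\end{equation}
We take expectations under $\PP$. A function $g$ of $b$ of degree at most $2D$ satisfies $\E_\PP g=\E[L^{\le2D}g]$. By the Cauchy--Schwarz inequality,
\begin{align*}
\E_\PP u&=\E[L^{\le2D}P_tv]+\E[L^{\le2D}\Tr F]\le\E v+\sqrt{(\Lambda^2-1)\Var v}+\Lambda r\eta,\\
(\E_\PP|H|)^2&\le\E_\PP|H|^2\le\Lambda\,(\E|F|^4)^{1/2}\le\Lambda r^{1/2}\eta^2 .
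\end{align*}
Substituting these bounds into (3) proves the theorem.\done

In particular, the theorem applies to sum-of-squares relaxations. When the instance appears only in the objective, it derives degree lower bounds from the low-degree likelihood ratio without constructing a moment matrix. An implication of this kind was conjectured in [15, 16].

To compute $\Lambda_D$, suppose that $x$ is uniform and that, given $x$, the coordinates of $b$ are independent with densities $L_{x,i}$. Then $L_I=\E_x\prod_{i\in I}(L_{x,i}-1)$. So, with $x$ and $x'$ independent and uniform,
\begin{equation}
\Lambda_D^2=\E_{x,x'}\sum_{|I|\le D}\ \prod_{i\in I}\big(\E[L_{x,i}L_{x',i}]-1\big).
\end{equation}
This is a truncation of the sum over assignment pairs used in [26, 27].

\sect{5. Lower Bounds for Random $k$-SAT, Model RD and Cliques}
We now obtain the main results. In each, $0<\varepsilon<1/2$ is fixed, and $c>0$ depends only on $\varepsilon$ and the constants of the model. In Theorem 4, $c$ does not depend on $\Delta$.

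\stmt{Theorem 4} Let $k\ge3$ and $1\le\Delta\le n^{k/2-1-\varepsilon}$. For every semidefinite relaxation of size at most
\[
\exp\left(\frac{c\,n}{\Delta^{2/(k-2)}\ln^2n}\right),
\]
a random $k$-SAT instance $b$ with $\Delta n$ clauses almost surely has $\sdp(b)\ge1-\varepsilon$.

\stmt{Theorem 5} Let $k\ge2$ and $\alpha>1/k$, and let $\rho$ and $p$ be arbitrary. For every semidefinite relaxation of size at most $\exp(cn/\ln n)$, an instance $b$ of Model RD almost surely has $\sdp(b)\ge1-\varepsilon$.

\smallskip
Theorem 4 is tight up to polylogarithmic factors in the exponent, by the refutation algorithms of [23] and, at low densities, by the trivial formulation of size $2^n$.

In both proofs we first fix the scopes. Coordinate $i$ of $b$ is then the sign vector, or the table of forbidden tuples, of constraint $i$. Each $f_x$ has degree at most 1.

\stmt{Lemma 7} Fix the scopes, let $t=\varepsilon/2$, and let $D\ge n^{\Omega(1)}$. Suppose that $x$ always satisfies $b$ under $\PP$, and that $\Lambda_{2D}\le2$. Then every relaxation of size at most $\exp(c_tD/(3\ln^2D))$ has $\sdp(b)\ge1-\varepsilon$ with probability $1-O(1/m)$ under $\mu$.

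{\bf Proof:} Apply Lemma 1 with the $md^k$ indicator functions of the events ``$x$ equals the tuple $a$ on scope $i$''. For a feasible matrix $Y$, call the corresponding diagonal entries $Y_{i,a}$. They are nonnegative. An affine identity that holds at every $B'_x$ holds on the affine hull. Hence $\sum_aY_{i,a}=1$, and the objective is
\[
\frac1m\sum_i\ \sum_{a\text{ allowed by }b_i}Y_{i,a}.
\]
It follows that $0\le v\le1$ and that changing one coordinate of $b$ changes $v$ by at most $1/m$. The Efron--Stein inequality gives $\Var v\le1/m$.

Under $\PP$ we have $(P_tf_x)(b)\ge e^{-t}$, since a constraint that is not resampled stays satisfied. Lemma 1 adds only polynomially many rows, so Theorem 3 gives $\E v\ge1-\varepsilon/2-o(1)$. Chebyshev's inequality and $\sdp\ge v$ complete the proof.\done

{\bf Proof of Theorem 4:} Choose $x\in\{\pm1\}^n$ uniformly. Choose the signs of each clause uniformly among those that make an odd number of its literals true. Then $x$ satisfies the formula. The factor for clause $i$ in (4) is the product of $x_lx'_l$ over the variables $l$ in its scope. So $\Lambda_{2D}^2-1$ counts the nonempty sets of at most $2D$ clauses in which every variable occurs an even number of times.

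A scope is a tuple of independent uniform variables, conditioned on an event of probability at least $1/2$. The probability that $kj$ independent uniform variables can be split into equal pairs is at most $(kj/n)^{kj/2}$. Put $K=n/\Delta^{2/(k-2)}$, so that $n^{\Omega(1)}\le K\le n$. The average of $\Lambda_{2D}^2-1$ over the scopes is at most
\[
\sum_{j=1}^{2D}\binom mj2^j\Big(\frac{kj}n\Big)^{kj/2}
\le\sum_{j=1}^{2D}\left(2ek^{k/2}\Big(\frac jK\Big)^{k/2-1}\right)^j.
\]
Take $D=\lfloor\gamma K\rfloor$ with $\gamma=\gamma(k)>0$ small. Then the $j$th term is at most $2^{-j}$, and it tends to 0 for each fixed $j$. So the sum is $o(1)$, and Lemma 7 applies to almost all choices of scopes.\done

{\bf Proof of Theorem 5:} We use the forced satisfiable instances of [27]. That is, $x$ is uniform and every constraint is conditioned to allow $x$. Put $\lambda=p/(1-p)$. The factor for constraint $i$ in (4) is $\lambda$ if $x$ and $x'$ agree on its scope, and 0 otherwise. Let $s$ be the number of variables on which they agree. It is binomial with parameters $n$ and $n^{-\alpha}$. The average of $\Lambda_{2D}^2$ over the scopes is at most $\E_s\Psi(s)$, where
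\[
\Psi(s)=\sum_{j\le2D}\frac{(\lambda m(s/n)^k)^j}{j!}\le\exp\big(\lambda m(s/n)^k\big).
\]
Fix $\sigma$ with $1/k<\sigma<\min(\alpha,1)$, and fix $0<a<1$ with $\lambda\rho a^{k-1}\le(\alpha-\sigma)/2$. Take $D=\lfloor\frac12\gamma n\ln n\rfloor$, where $0<\gamma<\lambda\rho$ is so small that $\gamma\ln(e\lambda\rho/\gamma)\le\alpha a/2$. There are three ranges of $s$.

If $s\le n^{1-\sigma}$, then $\Psi(s)=1+o(1)$, because $k\sigma>1$.

A value $s$ with $n^{1-\sigma}<s\le an$ has probability at most $\binom nsn^{-\alpha s}\le(en^{\sigma-\alpha})^s$, while $\Psi(s)\le n^{(\alpha-\sigma)s/2}$. These values contribute $o(1)$ in total.

The event $s>an$ has probability at most $2^nn^{-\alpha an}$. Here the truncation is needed. It gives
\[
\Psi(s)\le(e\lambda\rho/\gamma)^{\gamma n\ln n}\le n^{\alpha an/2},
\]
so this range also contributes $o(1)$.

Thus $\Lambda_{2D}^2$ has average $1+o(1)$. As it is at least 1, it is almost surely at most 4. Lemma 7 applies, and $D/\ln^2D=\Omega(n/\ln n)$.\done

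Theorem 4 also improves the two worst-case bounds of [19] quoted in the introduction.

\stmt{Corollary 1} Semidefinite relaxations of Max 3-SAT on $n$ variables with approximation ratio $7/8+\varepsilon$ have size $2^{\Omega(n/\ln^2n)}$. So do exact semidefinite formulations of the correlation polytope $\operatorname{conv}\{yy^{\mathsf T}:y\in\{0,1\}^n\}$.

{\bf Proof:} Let $\Delta$ be a large constant. By Hoeffding's inequality and a union bound, the optimum of random 3-SAT is almost surely at most $7/8+\varepsilon/4$. Theorem 4, with $\varepsilon/4$ in place of $\varepsilon$, gives the first claim.

For the second claim, fix the scopes. Extend $x\in\{0,1\}^n$ to $y=(x,w)\in\{0,1\}^{n+m}$, where $w_i=x_ax_{a'}$ is the product of the first two variables of scope $i$. On Boolean points, the quadratic polynomial $x_ax_{a'}-2x_aw_i-2x_{a'}w_i+3w_i$ is nonnegative, and it vanishes exactly when $w_i=x_ax_{a'}$. So these points $yy^{\mathsf T}$ are the vertices of a face of the correlation polytope on $n+m=O(n)$ variables. Every $\val_b(x)$ is an affine function of $yy^{\mathsf T}$. An exact formulation of the polytope, restricted to this face, is therefore a relaxation of the same size whose value equals the optimum. Theorem 4 applies again.\done

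For cliques, the truncated second moment stays bounded only on subgraphs with $O(\ln n)$ vertices, and Theorem 3 is too weak. Combining Lemma 6 with a random restriction gives the following result. Its proof is in the appendix.

\stmt{Theorem 6} For every semidefinite relaxation of Clique of size at most $n^{c\ln n}$, a graph $G\sim G(n,1/2)$ almost surely has $\sdp(G)\ge n^{1/2-\varepsilon}$.

\smallskip
The size bound is optimal up to $c$. Put $q=\lceil3\log_2n\rceil$. Use one nonnegative variable for each event ``$|S|=j$ and $S'\subseteq S$'' with $|S'|\le q$, and impose all affine identities among these events. This linear relaxation has size $n^{O(\ln n)}$. Almost surely $G$ has no $q$-clique. Counting non-edges in $q$-subsets then derives $\bar e_G(S)\ge j(j-1)/q^2$ whenever $|S|=j\ge q$, so the value of the relaxation is at most $q^2$.

\sect{6. Conclusions}
We have shown that no small semidefinite relaxation can certify that a random CSP of the kinds considered here is far from satisfiable, or that a random graph has no large clique. The only information needed about a CSP model is a truncated second moment for its forced satisfiable instances. Thus the calculation that locates the threshold of Model RD also proves hardness at every constant $\rho$ above that threshold.

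The results have three limits. First, as in [19], the feasible region may not depend on the signs, the forbidden tuples or the graph. Some restriction of this kind is necessary, since a region designed for one instance can simply encode its optimum. Second, Theorems 4 and 5 rule out certifying the bound $1-\varepsilon$ for fixed $\varepsilon$. They do not rule out certifying only that some clause fails. Third, the factor $\ln^2D$ in Theorem 1 comes from the factor $j^2$ in the tests, and we do not know whether it is necessary. Removing it would give the optimal bound $2^{\Omega(n)}$ for random 3-SAT.

\sect{References}
{\small
\begin{enumerate}
\item D. Achlioptas and A. Coja-Oghlan. Algorithmic barriers from phase transitions. In: {\it Proc. FOCS 2008}.
\item A. Atserias, I. Bonacina, S. de Rezende, M. Lauria, J. Nordstr\"om and A. Razborov. Clique is hard on average for regular resolution. {\it Journal of the ACM}, 68(4), 2021.
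\item B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra and A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. {\it SIAM Journal on Computing}, 48(2), 2019.
\item G. Braun, S. Fiorini, S. Pokutta and D. Steurer. Approximation limits of linear programs (beyond hierarchies). {\it Mathematics of Operations Research}, 40(3), 2015.
\item J. Bri\"et, D. Dadush and S. Pokutta. On the existence of 0/1 polytopes with high semidefinite extension complexity. {\it Mathematical Programming}, 153, 2015.
\item J. Brown-Cohen and P. Raghavendra. Extended formulation lower bounds for refuting random CSPs. In: {\it Proc. SODA 2020}.
\item S. O. Chan, J. Lee, P. Raghavendra and D. Steurer. Approximate constraint satisfaction requires large LP relaxations. {\it Journal of the ACM}, 63(4), 2016.
\item V. Chv\'atal and E. Szemer\'edi. Many hard examples for resolution. {\it Journal of the ACM}, 35(4), 1988.
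\item J. Conneryd. Random $(\log n)$-CNF formulas are hard for depth-2 Frege with modular gates. arXiv:2610.40397, 2026.
\item S. de Rezende, A. Potechin and K. Risse. Clique is hard on average for Sherali--Adams with bounded coefficients. arXiv:2404.16722, 2024.
\item A. Eskenazis and P. Ivanisvili. Polynomial inequalities on the Hamming cube. {\it Probability Theory and Related Fields}, 178, 2020.
\item S. Fiorini, S. Massar, S. Pokutta, H. R. Tiwary and R. de Wolf. Exponential lower bounds for polytopes in combinatorial optimization. {\it Journal of the ACM}, 62(2), 2015.
\item J. Gouveia, P. Parrilo and R. Thomas. Lifts of convex sets and cone factorizations. {\it Mathematics of Operations Research}, 38(2), 2013.
\item D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. {\it Theoretical Computer Science}, 259, 2001.
\item S. Hopkins. {\it Statistical Inference and the Sum of Squares Method}. Ph.D. Thesis, Cornell University, 2018.
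\item S. Hopkins, P. Kothari, A. Potechin, P. Raghavendra, T. Schramm and D. Steurer. The power of sum-of-squares for detecting hidden structures. In: {\it Proc. FOCS 2017}.
\item P. Kothari, R. Meka and P. Raghavendra. Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. In: {\it Proc. STOC 2017}.
\item P. Kothari, R. Mori, R. O'Donnell and D. Witmer. Sum of squares lower bounds for refuting any CSP. In: {\it Proc. STOC 2017}.
\item J. Lee, P. Raghavendra and D. Steurer. Lower bounds on the size of semidefinite programming relaxations. In: {\it Proc. STOC 2015}.
\item R. O'Donnell. {\it Analysis of Boolean Functions}. Cambridge University Press, 2014.
\item S. Pang. A degree--size relation for resolution over polynomials. arXiv:2610.00837, 2026.
\item G. Pisier and Q. Xu. Non-commutative $L^p$-spaces. In: {\it Handbook of the Geometry of Banach Spaces}, Vol. 2, 2003.
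\item P. Raghavendra, S. Rao and T. Schramm. Strongly refuting random CSPs below the spectral threshold. In: {\it Proc. STOC 2017}.
\item G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In: {\it Proc. FOCS 2008}.
\item E. M. Stein. Interpolation of linear operators. {\it Transactions of the American Mathematical Society}, 83, 1956.
\item K. Xu and W. Li. Exact phase transitions in random constraint satisfaction problems. {\it Journal of Artificial Intelligence Research}, 12, 2000.
\item K. Xu and W. Li. Many hard examples in exact phase transitions with application to generating hard satisfiable instances. arXiv:cs/0302001, 2003.
\item M. Yannakakis. Expressing combinatorial optimization problems by linear programs. {\it Journal of Computer and System Sciences}, 43(3), 1991.
\end{enumerate}}

\sect{Appendix}
We prove Theorem 6. Throughout, $n$ is large. Put
\[
\eta=\varepsilon/4,\qquad t=n^{-\eta},\qquad n_0=\lfloor n^{1-3\eta}\rfloor,\qquad w=\lceil2n^{1/2-\varepsilon}\rceil .
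\]
Fix an odd integer $\ell\ge8/\eta$. Let $s=\Theta(\ln n)$ be the largest integer with $27^{\ell s}\le n^{\eta/4}$.

To protect a hidden clique from the noise, we give each pair of vertices $\ell$ independent uniform $\pm1$ bits. The pair is an edge when their majority is $+1$. These bits are the coordinates of $b$, and the resulting graph $G$ has law $G(n,1/2)$. For a set $I$ of bits, let $\nu(I)$ be the set of vertices of the pairs involved. The {\it vertex degree} of a function $F$ is the largest $|\nu(I)|$ with $F_I\ne0$.

Let $g(b)$ be the indicator of the event $\sdp(G)\le w/2$. We must show that $\E g=o(1)$. By Lemmas 1 and 2, there are psd $r\times r$ matrices with
\[
g(b)\big(w/2-\val_G(S)\big)=\langle A_b,B_S\rangle,\qquad \Tr A_b\le n^3,\qquad\Tr B_S\le r .
\]
Here $A_b=0$ when $g(b)=0$. If $c$ is small enough, then $r\le n^{\eta s/8}$.

Let $Z$ be a uniform set of $n_0$ vertices. Let $\mathcal RF$ be the average of $P_tF$ over the bits of all pairs not contained in $Z$. Let $\mathcal R'F$ be the sum of the components of $\mathcal RF$ with $|\nu(I)|\le2s$. Since $\Pr(\nu(I)\subseteq Z)\le n^{-3\eta|\nu(I)|}$, orthogonality gives
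\begin{equation}
\E_Z\|\mathcal RF-\mathcal R'F\|_2\le n^{-3\eta s}\|F\|_2 .
\end{equation}

Given $Z$, define $\PP$ as follows. Choose a uniform $w$-subset $S$ of $Z$, set all bits inside $S$ to $+1$, and choose the other bits uniformly. The product of the bits in $I$ has expectation $a_I=\Pr(\nu(I)\subseteq S)$, and
\[
\sum_{I\ne\emptyset,\ |\nu(I)|\le4s}a_I^2\le\sum_{j=2}^{4s}n_0^j\,2^{\ell j^2/2}(w/n_0)^{2j}=o(1),
\]
because $w^2/n_0=O(n^{-5\eta})$ and $2^{2\ell s}\le n^{\eta/4}$. Inserting the indicator of $u,u'\in S$ replaces $a_I$ by a number in $[0,a_I]$. Hence every real function $f$ of vertex degree at most $4s$ satisfies
\begin{equation}
|\E_\PP f-\E f|\le o(1)\|f\|_2,\qquad |\E_\PP[\mathbf 1_{u,u'\in S}\,f]|\le2\|f\|_2 .
\end{equation}
We estimate $\Xi=\E_Z\E_\PP\langle(\mathcal R'A)(b),B_S\rangle$ in two ways.

\stmt{Upper bound.} Let $h_{uu'}$ be the indicator that $uu'$ is a non-edge. For $|S|=w$,
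\[
\langle\mathcal R'A,B_S\rangle=-\frac w2\,\mathcal R'g+\beta\sum_{\{u,u'\}\subseteq S}\mathcal R'(gh_{uu'}).
\]
By (6), $\E_\PP\mathcal R'g=\E g+o(1)$.

Fix $u,u'\in Z$, and let $\iota$ be the indicator that all $\ell$ bits of this pair are $+1$. Under $\PP$ we have $\iota=1$ whenever $u,u'\in S$. If $\iota=1$, the noise must resample at least $\ell/2$ bits to remove the edge. Thus
\[
0\le\iota\,\mathcal R(gh_{uu'})\le\iota\,\mathcal Rh_{uu'}\le2^\ell t^{\ell/2}=O(n^{-4}).
\]
The function $\iota\,\mathcal R'(gh_{uu'})$ has vertex degree at most $2s+2\le4s$. By (5) and (6), each pair therefore contributes at most $\beta\cdot O(n^{-4}+n^{-3\eta s})$ to $\Xi$. Since $\beta\le n$,
\begin{equation}
\Xi\le-\frac w2\big(\E g-o(1)\big)+o(1).
\end{equation}

\stmt{Lower bound.} Apply Lemma 6 to $A$, with $R$ a power of two between $\ln^3n$ and $2\ln^3n$. We get $P_tA=WW^*+E$ with
\[
\|W\|_2^2\le n^3,\qquad\E|E|\le r^{1/4}\|E\|_4\le e^{-\Omega(\ln^3n)}.
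\]
For $z=1+t/576$ we also have $\|T_zW\|_2\le r^{1/2}\|T_zW\|_8\le e^{O(\ln^4n)}$. Hence the components $W_I$ with $|I|>n^{2\eta}/2$ have total squared norm $e^{-\Omega(n^\eta)}$. For each remaining $I$ we have $|\nu(I)|\le n^{2\eta}$, and so
\[
\Pr(|\nu(I)\cap Z|>s)\le(n^{2\eta}n^{-3\eta})^s=n^{-\eta s}.
\]
Let $V$ be the sum of the $W_I$ with $|\nu(I)\cap Z|\le s$. Then $\|V\|_2\le\|W\|_2$ and $\E_Z\|W-V\|_2^2\le2n^{3-\eta s}$.

Let $Q$ be the real part of the average of $VV^*$ over the bits of all pairs not contained in $Z$. It is psd and has vertex degree at most $2s$. Put $H=\mathcal R'A-Q$. By (5) and the Cauchy--Schwarz inequality,
\[
\E_Z\E|H|\le n^{3-3\eta s}+\E|E|+2\|W\|_2\,\E_Z\|W-V\|_2\le4n^{3-\eta s/2}.
\]

Fix $Z$ and write $M_j=(\E|H|^j)^{1/j}$. The function $H$ has vertex degree at most $2s$, so its degree in the bits is at most $2\ell s^2$. Bonami's inequality [20] states that $\|f\|_4\le3^{\deg f/2}\|f\|_2$ for real functions on the uniform cube. Applied to the entries of $H$, it gives $M_4\le3^{\ell s^2}M_2$. H\"older's inequality gives $M_2\le M_1^{1/3}M_4^{2/3}$. Therefore
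\[
M_4\le27^{\ell s^2}M_1\le n^{\eta s/4}M_1.
\]
Applying (6) to $|H|^2$ yields $\E_\PP|H|\le\sqrt2\,M_4$. Since $\langle Q,B_S\rangle\ge0$ and $|B_S|\le r$, we conclude that
\[
\Xi\ge-r\,\E_Z\E_\PP|H|\ge-6r\,n^{3-\eta s/4}=-o(1).
\]
Together with (7), this gives $\E g=o(1)$.\done

\end{document}
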